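\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\depth}{depth}
\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathcal X}

\title{Parameterized Leaf Power Recognition without Sparsity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph is a $k$-leaf power if its vertices are the leaves of a tree in which two leaves are within distance $k$ exactly when they are adjacent in the graph. Eppstein and Havvaei recognized these graphs in linear time when both $k$ and the degeneracy are bounded. For arbitrary graphs, the best known bound is Lafond's $n^{f(k)}$, where $f$ grows like a tower. We show that recognition is fixed-parameter tractable in $k$ alone. Our algorithm takes time $k^{O(1)}m+2^{O(k^2\log k)}n$ on graphs with $n$ vertices and $m$ edges, which is linear for every fixed $k$. A variant takes time $2^{O(k^2)}n^{O(1)}$. We also reduce 3-SAT with $M$ clauses to instances with $k=O(\sqrt M)$. Hence no algorithm runs in time $2^{O(k^{2-\varepsilon})}n^{O(1)}$, unless the Satisfiability Hypothesis of Stearns and Hunt fails.
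\end{abstract}

\section{Introduction}

A \emph{$k$-leaf root} of a graph $G$ is a tree with leaf set $V(G)$ in which two leaves are at distance at most $k$ if and only if they are adjacent in $G$. The graphs that have such a tree are the \emph{$k$-leaf powers} of Nishimura, Ragde and Thilikos~\cite{NRT}. The definition comes from phylogenetics: the vertices are species, the edges record which species are similar, and a leaf root is an evolutionary tree that explains the similarities.

Eppstein and Havvaei~\cite{EH} proved that recognizing $k$-leaf powers is fixed-parameter tractable in $k$ and the degeneracy $d$ together, with running time $(dk)^{O(d)}n$. Leaf powers can be dense, however, even for $k=2$. Lafond~\cite{Laf} gave the first algorithm that is polynomial on all graphs for each fixed $k$. The degree of his polynomial is a tower whose height grows with $k$, and he left open whether there is a fixed-parameter algorithm in $k$ alone.

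\subsection{New Results}

We remove the degeneracy from the theorem of Eppstein and Havvaei while keeping its linear running time. Our algorithm finds a $k$-leaf root, or reports that none exists, in time
\[
k^{O(1)}m+2^{O(k^2\log k)}n
\]
(Theorem~\ref{thm:main}). It has three ingredients.
\begin{itemize}
\item A leaf root can be folded into three trees of depth $O(k)$. For a chordal graph, any such folding can be unfolded into a leaf root.
\item Although a $k$-leaf power may have large treewidth, the cover graph of the intersections of its maximal cliques has treewidth $O(k)$. This cover graph can be built in time $k^{O(1)}(n+m)$.
\item Across each of the resulting cuts, a partial solution is described by $O(k)$ balls and the positions of $O(k^2)$ vertices, however many vertices have neighbors on the other side.
\end{itemize}
With a different choice of cuts, the same dynamic program takes time $2^{O(k^2)}n^{O(1)}$ (Theorem~\ref{thm:square}).

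We then give evidence that the square is necessary. Theorem~\ref{thm:lower} transforms a 3-SAT formula with $M$ clauses into an equivalent instance with $k=O(\sqrt M)$. The \emph{Satisfiability Hypothesis}~\cite{SH}, in the form we use, says that there is no $\varepsilon>0$ for which 3-SAT can be solved in time $2^{O(M^{1-\varepsilon})}$. Under this hypothesis the best possible parameter dependence is $2^{k^{2\pm o(1)}}$, and Theorem~\ref{thm:main} attains it together with linear dependence on the input size. We avoid the stronger Exponential Time Hypothesis in view of recent reports that it fails; see~\cite{MIT}. The reduction itself is unconditional.

\subsection{Related Work}

The following was known in addition to~\cite{EH,Laf}.
\begin{itemize}
\item Recognition takes linear time for $k\le5$~\cite{BL,BLS,CK}, and Ducoffe~\cite{Duc} gave a polynomial algorithm for $k=6$.
\item For $k\ge5$, no finite set of forbidden induced subgraphs characterizes the $k$-leaf powers among strongly chordal graphs~\cite{DLNV}.
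\item Recognition is NP-complete when $k$ is part of the input, even in unary~\cite{DLN}.
\item On several special graph classes, the least possible $k$ can be found in linear time. See Ceban and Rosenke~\cite{CR}, who also give a recent account of the general problem.
\end{itemize}

Several of our tools have precedents. Eppstein and Havvaei use depths modulo $k$ to embed a leaf root into a graph product. Building a tree from nested connected components, as in Lemma~\ref{lem:heights}, goes back to~\cite{ASSU,FKW}. The cover graph of clique intersections is the \emph{clique arrangement} of Nevries and Rosenke~\cite{NR}, and our construction of it resembles Lehel's tree sequences~\cite{Leh}. Ducoffe~\cite{Duc} studies the centers and diameters of clique intersections in a root. Summarizing a partial root by a subtree and the distances to nearby leaves is the approach of~\cite{CJL,EH,Laf}. Theorem~\ref{thm:square} inserts vertices one at a time, as in iterative compression~\cite{RSV}. The lower bound uses powers of paths to force distances, as in~\cite{WB}, and a grouping argument in the spirit of~\cite{Cyg}.

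\subsection{Organization}

Section~\ref{sec:prelim} collects definitions and background. Section~\ref{sec:fold} describes the folding and Section~\ref{sec:decomp} constructs the cuts. Section~\ref{sec:dp} combines them into the two algorithms. Section~\ref{sec:lower} proves the lower bound, and Section~\ref{sec:conclusion} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Definitions}

The input is a simple graph $G=(V,E)$ with $n$ vertices and $m$ edges, and $N[v]$ denotes the closed neighborhood of $v$. The cases $k\le2$ are trivial, so we assume $k\ge3$ and put
\[
\ell=k-2.
\]
A \emph{placement} of $G$ is a map from $V$ to the nodes of a tree, not necessarily injective, such that distinct vertices are adjacent exactly when their images are within distance $\ell$. A graph is a $k$-leaf power if and only if it has a placement. Indeed, for $n\ge3$ we can move each leaf of a leaf root to its neighbor. Conversely, we can attach a new leaf for each vertex of a placement and prune the unused branches. Graphs with $n\le2$ have both.

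We identify vertices with their images when measuring distances. A \emph{point} of a tree is a node or the midpoint of an edge. In a rooted tree, $\lambda(u,v)$ denotes the depth of the lowest common ancestor of the points $u$ and $v$. Thus
\begin{equation}\label{eq:lca}
\dist(u,v)=\depth(u)+\depth(v)-2\lambda(u,v),\qquad
\lambda(u,v)\ge\min\{\lambda(u,x),\lambda(x,v)\}.
\end{equation}

\subsection{Balls}

Fix a placement. For a point $p$, let $B(p,\rho)$ be the set of vertices within distance $\rho$ of $p$. A nonempty set of this form is a \emph{ball}. For a nonempty set $X$ of vertices, the \emph{radius} $r(X)$ is half its diameter, and the \emph{center} $c(X)$ is the midpoint of a longest path between two of its members.

\begin{lemma}\label{lem:balls}
For every point $p$ we have $\max_{x\in X}\dist(p,x)=\dist(p,c(X))+r(X)$. Consequently:
\begin{enumerate}
\item[(a)] Every ball containing $X$ contains $B(c(X),r(X))$. So $X$ is a ball if and only if $X=B(c(X),r(X))$, and nonempty intersections of balls are balls.
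\item[(b)] If $X\subseteq Y$, then $\dist(c(X),c(Y))\le r(Y)-r(X)$. If in addition some ball contains $X$ but not $Y$, then $r(X)<r(Y)$.
\item[(c)] The center and radius of a union are determined by those of its parts, and the center lies in the subtree spanned by their centers.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a,b$ be the ends of the longest path. From any point $p$, the path to at least one of $a,b$ passes through $c(X)$. This gives the inequality $\ge$. Taking $p\in X$ shows that all of $X$ is within $r(X)$ of $c(X)$, which gives $\le$. Part (a) follows by the triangle inequality. For (b), take $p=c(Y)$; equal radii then force equal centers, and (a) applies. For (c), the center of the union is the unique point minimizing the maximum of the functions $\dist(p,c(X))+r(X)$ of the parts. Moving toward the spanned subtree decreases all of these functions.
\end{proof}

Closed neighborhoods are balls, and hence so are their nonempty intersections. These include the maximal cliques.

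\subsection{Known Algorithms}

A \emph{join tree} of a family of sets is a tree on its members in which the members containing any given element form a subtree. We use the following facts.
\begin{itemize}
\item Leaf powers are chordal~\cite{NRT}. In linear time one can test chordality and list the maximal cliques of a chordal graph. There are at most $n$ of them, of total size at most $n+m$; see~\cite{TY}.
\item A family has a join tree if and only if all its elements can be removed by repeatedly deleting a set contained in another set, or an element lying in only one set~\cite{BFMY}. One can find a join tree, or report that there is none, in time linear in the total size of the family~\cite{TY}.
\item Given a graph on $n'$ vertices and an integer $t$, in time $2^{O(t)}n'$ one can either find a tree decomposition of width at most $2t+1$ or conclude that the treewidth exceeds $t$~\cite{Kor}.
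\end{itemize}
We work on a word RAM. Membership in explicitly listed sets, and in particular adjacency, can be tested in constant time after linear preprocessing, by using uninitialized arrays~\cite[Exercise~2.12]{AHU}.

\section{Folding Leaf Roots into Shallow Trees}\label{sec:fold}

We first show that a placement can be rebuilt from the depths of its vertices. For a \emph{height function} $h\colon V\to\mathbb Z$, give each pair of vertices the weight
\[
w(u,v)=\bigl\lceil (h(u)+h(v)-\ell)/2\bigr\rceil .
\]
A path of $G$ is \emph{bad} if its ends $u,v$ are distinct and nonadjacent and all its edges have weight at least $w(u,v)$. Adding a constant to $h$ does not change which paths are bad. We call $h$ \emph{smooth} if $|h(u)-h(v)|\le\ell$ for every edge $uv$. In that case every edge satisfies $w(u,v)\le\min\{h(u),h(v)\}$.

\begin{lemma}\label{lem:heights}
The depth function of a rooted placement is smooth and has no bad path. Conversely, from a smooth height function without bad paths one can construct a placement in time $O(\ell n+m)$.
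\end{lemma}

\begin{proof}
A depth function is clearly smooth. By~\eqref{eq:lca}, distinct vertices $u,v$ are adjacent exactly when $\lambda(u,v)\ge w(u,v)$. The second part of~\eqref{eq:lca} then excludes bad paths.

For the converse we may assume that $G$ is connected, since trees for different components can be joined by paths of length $\ell+1$. Let $G_t$ consist of the vertices of height at least $t$ and the edges of weight at least $t$. Let $t_0$ be the largest $t$ for which $G_t$ is connected and spanning. Form a tree with a node $(t,C)$ for each $t\ge t_0$ and each component $C$ of $G_t$. For $t>t_0$, its parent is $(t-1,C')$, where $C'\supseteq C$. Place $v$ at the node $(h(v),C)$ with $v\in C$.

Then $\dist(u,v)=h(u)+h(v)-2t$, where $t$ is largest such that $u$ and $v$ are connected in $G_t$. This distance is at most $\ell$ exactly when $t\ge w(u,v)$. That holds for edges, and it fails for non-edges because no path is bad.

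To build the tree, sweep $t$ downward, keeping component labels only for vertices with height in $[t,t+\ell]$. Both ends of an edge of weight $t$ lie in this range. For $t>t_0$, every component of $G_t$ contains such a vertex, because an edge of smaller weight leaves it. Each vertex is handled $O(\ell)$ times and each edge once.
\end{proof}

\begin{lemma}\label{lem:short}
If a smooth height function has a bad path, then it has one on which all heights differ by at most $2\ell$.
\end{lemma}

\begin{proof}
Take a shortest bad path, with ends $u,v$. If it has two edges, smoothness suffices. Otherwise put $t=w(u,v)$. All heights on the path are at least $t$. Since $h(u)+h(v)\le2t+\ell$, both ends have height at most $t+\ell$.

Suppose that a vertex $y$ of maximum height on the path has $h(y)>t+2\ell$. Its neighbors $x,z$ on the path have height above $t+\ell$, so
\[
t\le w(x,z)\le\min\{w(x,y),w(y,z)\}.
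\]
If $xz$ is an edge, skipping $y$ gives a shorter bad path. If not, then $x,y,z$ is a shorter bad path. Hence all heights lie in $[t,t+2\ell]$.
\end{proof}

It is therefore enough to know heights modulo $6\ell$. A coloring $\chi\colon V\to\mathbb Z_{6\ell}$ is \emph{smooth} if the color difference along each edge is congruent to an integer in $[-\ell,\ell]$. For $j\in\{0,1,2\}$, let $h_j(v)\in[0,6\ell-1]$ be the residue of $\chi(v)-2\ell j$, and define the \emph{band}
\[
U_j=\{v:\ell<h_j(v)\le5\ell\}.
\]
Every vertex lies in some band. A \emph{folding} of $G$ consists of a smooth coloring and, for each $j$, a rooted placement of $G[U_j]$ in which each vertex $v$ has depth $h_j(v)$.

\begin{lemma}\label{lem:fold}
\begin{enumerate}
\item[(a)] If $G$ has a placement, then it has a folding with the following property: for every intersection $Z$ of one or more closed neighborhoods of $G$, each nonempty set $Z\cap U_j$ is a ball of the placement of $G[U_j]$.
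\item[(b)] If $G$ is chordal and has a folding, then a placement of $G$ can be computed from the coloring in time $O(\ell n+m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Root the placement and color all nodes by depth modulo $6\ell$. Fix $j$, and extend the tree upward by a path, continuing the coloring, until its top node has $h_j=0$. Delete the edge above each node with $h_j=0$, and identify the top nodes of all the resulting pieces. Every $v\in U_j$ now has depth $h_j(v)$.

Two vertices of $U_j$ in the same piece keep their distance. Two in different pieces are now more than $2\ell$ apart, and they were so before. Indeed, if the two tops had equal depth, the path between the vertices passed through both tops. Otherwise the depths of the vertices differed by at least $6\ell-(4\ell-1)$. So we have a placement of $G[U_j]$ that agrees with the original on all distances up to $2\ell$.

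Let $X=Z\cap U_j$ be nonempty. Its diameter is at most $2\ell$. By Lemma~\ref{lem:balls}, a vertex $v\in U_j$ lies in $B(c(X),r(X))$ exactly when it is within $2r(X)$ of every member of $X$. This condition is the same in both trees, and in the original tree it implies $v\in Z$. Hence $X$ is a ball in the new tree.

(b) Label each oriented edge by the integer in $[-\ell,\ell]$ congruent to its color difference. The sum around a triangle is a multiple of $6\ell$ of absolute value at most $3\ell$, so it is zero. By splitting along chords, the sum around every cycle is zero. Thus $\chi$ is the reduction of a smooth height function $h$, which a graph search finds.

Suppose that $h$ has a bad path, and choose it as in Lemma~\ref{lem:short}. Choose $j$ so that a vertex of minimum height on the path has $h_j\in(\ell,3\ell]$. Then the path lies in $U_j$, and $h-h_j$ is constant on it. So it is bad for the depth function of the placement of $G[U_j]$, contrary to Lemma~\ref{lem:heights}. The converse part of that lemma now gives the placement.
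\end{proof}

\section{Decomposing Dense Leaf Powers}\label{sec:decomp}

A \emph{decomposition of width $s$} of $G$ is a rooted binary tree whose nodes are vertex sets. The root is $V$, the leaves are the singletons, and each internal node is the disjoint union of its two children. Each node $A$ carries a family $\F(A)$ of at most $s$ subsets of $A$, subject to three conditions, in which the empty union is allowed.
\begin{enumerate}
\item[(D1)] Each member of $\F(A)$ has the form $Z\cap A$, where $Z$ is an intersection of one or more closed neighborhoods.
\item[(D2)] For each vertex $b\notin A$, the set $N[b]\cap A$ is a union of members of $\F(A)$.
\item[(D3)] For each ancestor $A'$ of $A$ and each $Z\in\F(A')$, the set $Z\cap A$ is a union of members of $\F(A)$.
\end{enumerate}
In this section we find a decomposition of width $O(k)$.

Let $\X$ be the family of nonempty intersections of maximal cliques. Let $\Gamma$ be its cover graph, with an arc $X\to Y$ when $X\subsetneq Y$ and no member of $\X$ lies strictly between them. For a vertex $v$, let $\langle v\rangle$ be the smallest member of $\X$ containing $v$. For $X\in\X$, let $X^+=\bigcap_{x\in X}N[x]$. This is the union of the maximal cliques containing $X$, so $\langle v\rangle^+=N[v]$.

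\begin{lemma}\label{lem:tw}
If $G$ has a placement, then $\Gamma$ has treewidth at most $2\ell+1$.
\end{lemma}

\begin{proof}
Let $T'$ be the tree formed by the points of the placement, rooted arbitrarily. For $\rho\in\{0,\frac12,\dots,\frac\ell2\}$, a nonempty set $B(p,\rho)$ is a clique, so it lies in a smallest member $Z(p,\rho)$ of $\X$. We say that these members \emph{appear} at $p$. At most $\ell+1$ members appear at any point. Each $X\in\X$ is a ball of radius at most $\ell/2$, so it appears at $c(X)$. Let $T_X$ be the maximal subtree of $T'$ that contains $c(X)$ and throughout which $X$ appears.

Consider an arc $X\to Y$, and move a point $p$ from $c(X)$ to $c(Y)$. The balls $B(p,r(X)+\dist(p,c(X)))$ increase, and by Lemma~\ref{lem:balls}(b) they lie between $X$ and $Y$ and have radius parameter at most $r(Y)$. The corresponding members of $\X$ therefore equal $X$ on an initial part of the path and $Y$ on the rest. So $T_X$ and $T_Y$ intersect or are adjacent. Put $X$ in the bag of $p$ whenever $T_X$ contains $p$ or its parent. This is a tree decomposition of $\Gamma$ with bags of size at most $2\ell+2$.
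\end{proof}

\begin{lemma}\label{lem:join}
Every family of balls of a placement has a join tree.
\end{lemma}

\begin{proof}
Root the tree and let $v$ be a deepest vertex. Suppose that $\dist(v,a)\le\dist(v,b)$ for vertices $a,b$. The midpoints of the paths from $v$ to $a$ and to $b$ both lie on the path from $v$ to the root. Hence $a$ is within $\dist(v,b)/2$ of the second midpoint. By Lemma~\ref{lem:balls}(a), every ball containing $v$ and $b$ contains $a$. So the balls containing $v$ are nested. Delete all but a largest one, delete $v$, and repeat on the remaining vertices.
\end{proof}

\begin{lemma}\label{lem:gamma}
For a chordal graph $G$, in time $k^{O(1)}(n+m)$ we can either conclude that $G$ has no placement, or compute $\Gamma$, all $\langle v\rangle$, and the lists of elements of all sets $X$ and $X^+$. In the latter case $\Gamma$ has $O(kn)$ nodes and arcs.
\end{lemma}

\begin{proof}
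Let $\X_0$ be the family of maximal cliques. Given $\X_i$, find a join tree, and let $\X_{i+1}$ consist of the nonempty sets $X\cap Y$ over its edges $XY$. Record an arc from $X\cap Y$ to each of $X,Y$ that differs from it. Equal sets are identified by radix sorting. Charging each intersection to the child end of its edge shows that neither the number of sets nor their total size increases.

If $G$ has a placement, the join trees exist by Lemma~\ref{lem:join}. Moreover, each member of $\X_{i+1}$ is a proper subset of a member of $\X_i$, so by Lemma~\ref{lem:balls}(b) the maximum radius drops in every round. We may therefore reject unless all the join trees exist and $\X_{\ell+1}$ is empty.

Fix $Z\in\X$, and let $\X_i(Z)$ consist of the members of $\X_i$ that contain $Z$. They form a subtree of the join tree, and $\X_{i+1}(Z)$ consists of the intersections along the edges of this subtree. Their common intersection is $Z$ for $i=0$, and it is preserved in the next round whenever $|\X_i(Z)|\ge2$. So the last nonempty family $\X_i(Z)$ is $\{Z\}$. Each member of an earlier $\X_i(Z)$ equals, or receives an arc from, a member of $\X_{i+1}(Z)$. Thus all of $\X$ is generated, and reachability along the recorded arcs is containment.

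Next we discard the transitive arcs. Process the sets $Y$ by increasing size. One backward search from the recorded predecessors of $Y$, in the finished part of $\Gamma$, finds those that are properly contained in another predecessor. The remaining ones are the predecessors of $Y$ in $\Gamma$. The sets $\langle v\rangle$ are read off from the lists. Finally, for each $v$, search forward from $\langle v\rangle$ and then backward from all nodes reached. This finds exactly the sets $X$ with $v\in X^+$.

Each search visits only subsets of one set $W$, namely $Y$ or $N[v]$. In a placement, $W$ spans a subtree with $O(\ell|W|)$ points. A ball is determined by its center and radius, so $O(\ell^2|W|)$ members of $\X$ lie in $W$. By Lemma~\ref{lem:tw} they induce $O(\ell^3|W|)$ arcs. The searches thus take total time $O(\ell^4(n+m))$, and we reject if they exceed this bound.
\end{proof}

\begin{lemma}\label{lem:decomp}
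For a chordal graph $G$, in time $k^{O(1)}m+2^{O(k)}n$ we can either conclude that $G$ has no placement, or find a decomposition of width at most $8\ell+8$. Whether a given vertex of $A$ belongs to a given member of $\F(A)$ can be tested in constant time.
\end{lemma}

\begin{proof}
Compute $\Gamma$. By Lemma~\ref{lem:tw} and~\cite{Kor}, we either reject or obtain a tree decomposition of $\Gamma$ with bags of size at most $4\ell+4$. Root it, give each vertex $v$ a private leaf with bag $\{\langle v\rangle\}$, and make the tree binary by duplicating bags. For a node $\tau$, let $A$ be the set of vertices whose private leaves descend from $\tau$. Let $\F(A)$ consist of $X\cap A$ and $X^+\cap A$ for all $X$ in the bag of $\tau$, represented by pointers to $X$ and $X^+$. Condition (D1) holds.

Call a node of $\Gamma$ \emph{inner} if it occurs in a bag at or below $\tau$, and \emph{outer} if it occurs in a bag that is not strictly below $\tau$. Every path between an inner and an outer node meets the bag of $\tau$. Let $Y$ be outer and let $v\in A$, so that $\langle v\rangle$ is inner.
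\begin{itemize}
\item If $v\in Y$, a directed path from $\langle v\rangle$ to $Y$ gives a set $X$ in the bag with $v\in X\subseteq Y$.
\item If $v\in Y^+$, take a maximal clique $Q\supseteq Y\cup\{v\}$. If $Q$ is outer, the first case gives $X$ in the bag with $v\in X\subseteq Q\subseteq Y^+$. If $Q$ is inner, a directed path from $Y$ to $Q$ gives $X$ in the bag with $Y\subseteq X\subseteq Q$, and then $v\in X^+\subseteq Y^+$.
\end{itemize}
So $Y\cap A$ and $Y^+\cap A$ are unions of members of $\F(A)$. This gives (D3), and the case $Y=\langle b\rangle$ gives (D2). To finish, delete the nodes with $A=\emptyset$ and suppress those with only one child.
\end{proof}

\section{Dynamic Programming Algorithm}\label{sec:dp}

Fix a decomposition of width $s\ge1$. We search for a folding from the leaves upward.

\subsection{Signatures of Partial Foldings}

Consider a node $A$ and a folding of $G[A]$, or the restriction to $A$ of a folding of $G$. It is \emph{faithful at $A$} if, for each band $U$ and each $X\in\F(A)$, the set $X\cap U$ is empty or is a ball of the placement restricted to $A\cap U$. By (D1), the folding in Lemma~\ref{lem:fold}(a) is faithful at every node.

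For each band $U$ we make the following definitions.
\begin{itemize}
\item The \emph{core} is the smallest subtree containing the root and the centers of the nonempty sets $X\cap U$, for $X\in\F(A)$. If a center is the midpoint of an edge, the core contains the whole edge. The core has at most $s$ leaves and $5\ell s+1$ nodes.
\item A vertex $a\in A\cap U$ \emph{occupies the position} $(p,t)$ if its deepest ancestor in the core is $p$ and its depth is $t$. Its distance to a point $y$ of the core is then $t+\depth(y)-2\lambda(p,y)$.
\item The \emph{type} of a position is the set of those $X\in\F(A)$ meeting $U$ for which its distance to $c(X\cap U)$ is at most $r(X\cap U)$. A member of $\F(A)$ that contains $a$ always belongs to the type of the position of $a$. In a faithful folding the converse holds too.
\item The position $(p',t)$ \emph{hides} $(p,t)$ if they have the same type and $p'$ is a proper descendant of $p$. An occupied position is \emph{exposed} if no occupied position hides it.
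\end{itemize}
The \emph{signature at $A$} records the set of colors used on each member of $\F(A)$. For each band it also records the core, the centers and radii labeled by the members of $\F(A)$, and the exposed positions. Signatures are compared up to isomorphism of the labeled rooted cores.

\begin{lemma}\label{lem:count}
If $s=O(\ell)$, then there are $2^{O(\ell^2\log(\ell+1))}$ signatures at $A$. If in addition $\F(A)$ is the union of two chains under inclusion, then there are $2^{O(\ell^2)}$.
\end{lemma}

\begin{proof}
The color sets and the shapes of the cores take $O(\ell s)$ bits, and the centers and radii take $O(s\log(\ell s+1))$ bits. It remains to encode the exposed positions.

Fix a band and a depth $t$. Whether $X$ belongs to the type of $(p,t)$ is decided by a lower bound on $\lambda(p,c(X\cap U))$. The core nodes $p$ that satisfy this bound, if there are any, are the descendants of a single node. Hence deleting at most $s$ edges splits the core into pieces on which the type is constant. These pieces have at most $2s$ leaves in total. Within one piece, no exposed position of depth $t$ has its node above that of another. So at most $2s$ positions of depth $t$ are exposed. In all there are $O(\ell s)$ exposed positions, each described by $O(\log(\ell s+1))$ bits.

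By Lemma~\ref{lem:balls}(b), the centers of a chain lie on a walk whose length is at most the largest radius, which is $O(\ell)$. With two chains the core therefore has $O(\ell)$ nodes. There are then only $O(\ell^2)$ positions, and one bit for each suffices.
\end{proof}

Suppose that a folding $\Phi$ of $G$ and a folding $\Psi$ of $G[A]$ have the same signature at $A$. To \emph{substitute} $\Psi$ into $\Phi$, take the disjoint union of their trees in each band and identify the two copies of the core. The result is again a rooted tree. Vertices of $A$ take their colors and locations from $\Psi$, and all other vertices keep those of $\Phi$.

\begin{lemma}\label{lem:substitute}
If $\Psi$ is faithful at $A$, then substitution produces a folding $\Phi'$ of $G$. If $\Phi$ is faithful at an ancestor $A'$ of $A$, then so is $\Phi'$.
\end{lemma}

\begin{proof}
Let $ab$ be an edge with $a\in A$ and $b\notin A$. By (D2), we have $a\in X\subseteq N[b]$ for some $X\in\F(A)$. The new color of $a$ was already used on $X$ in $\Phi$. Hence the new coloring is smooth.

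Fix one of the three bands, with vertex set $U$ in $\Phi$ and $U'$ in $\Phi'$. A member of $\F(A)$ meets $U$ if and only if it meets $U'$. We prove the following claim.
\begin{quote}
Let $W$ be a union of members of $\F(A)$, and let $y$ be a point of the old tree. If $B(y,\rho)\cap A=W\cap U$ in $\Phi$, then $B(y,\rho)\cap A=W\cap U'$ in $\Phi'$.
\end{quote}
Let $a\in W\cap U'$, and choose $X\in\F(A)$ with $a\in X\subseteq W$. The old set $X\cap U$ and the new set $X\cap U'$ have the same center $c$ and radius $r$. So $\dist(a,y)\le r+\dist(c,y)\le\rho$, where the last inequality is Lemma~\ref{lem:balls} applied in $\Phi$.

Conversely, let $a\in A\cap U'$ be within $\rho$ of $y$, and let $(p,t)$ be its position. The path from $a$ to $p$ meets the old tree only at $p$, so $\lambda(a,y)=\lambda(p,y)$. Some exposed position $(p',t)$ of $\Psi$ equals or hides $(p,t)$. As the signatures agree, a vertex $a^*\in A\cap U$ occupies $(p',t)$ in $\Phi$. There it has depth $t$ and descends from $p$, so by~\eqref{eq:lca} it is within $\rho$ of $y$. Hence $a^*\in X\subseteq W$ for some $X\in\F(A)$. This $X$ belongs to the type of $(p',t)$, which is also the type of $(p,t)$. Since $\Psi$ is faithful, $a\in X$. This proves the claim.

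For $b\in U\setminus A$, apply the claim with $y=b$, $\rho=\ell$ and $W=N[b]\cap A$. It shows that all pairs with exactly one vertex in $A$ are represented correctly. All other pairs have the same distance as in $\Psi$ or in $\Phi$. So $\Phi'$ is a folding.

Finally, let $Z\in\F(A')$ meet $U'$. By (D3) it also meets $U$. As $\Phi$ is faithful at $A'$, we have $Z\cap U=B(y,\rho)\cap A'$ in $\Phi$ for some $y$ and $\rho$. The claim with $W=Z\cap A$ gives $Z\cap U'=B(y,\rho)\cap A'$ in $\Phi'$.
\end{proof}

\subsection{Filling the Tables}

For each node $A$ we compute a table of foldings of $G[A]$ that are faithful at $A$, keeping at most one for each signature.
\begin{itemize}
\item If $A=\{v\}$, we try each color for $v$. In each band containing $v$, the tree is a path from the root to $v$. In any other band it is a single node.
\item If $A$ has children $A_1,A_2$, we try each pair of entries from their tables. In each band we try every \emph{overlay} of the two cores, meaning an identification of a subtree of one with a subtree of the other by an isomorphism that matches the two roots. The two trees are otherwise kept disjoint. We store the result if it is a folding of $G[A]$, is faithful at $A$, and has a new signature.
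\end{itemize}

\begin{lemma}\label{lem:correct}
A chordal graph $G$ has a placement if and only if the table of $V$ is nonempty.
\end{lemma}

\begin{proof}
An entry of that table gives a placement by Lemma~\ref{lem:fold}(b). Conversely, suppose that $G$ has a placement, and process the nodes in postorder. We maintain a folding $\Phi$ of $G$ with two properties: it is faithful at every unprocessed node, and its signature at every maximal processed node occurs in the table of that node. Lemma~\ref{lem:fold}(a) provides the initial $\Phi$.

The table of a leaf contains every possible signature. At a node $A$ with children $A_1,A_2$, substitute into $\Phi$ the stored entry with the matching signature at $A_1$, and then do the same at $A_2$. A substitution at $A_i$ does not affect signatures or faithfulness at nodes disjoint from $A_i$. By Lemma~\ref{lem:substitute}, it preserves faithfulness at the ancestors of $A_i$. In each band, the two substituted trees now meet exactly in the intersection of their cores. So the restriction of $\Phi$ to $A$ is, apart from unused nodes, one of the candidates tried at $A$. It is faithful at $A$, and hence its signature is stored.
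\end{proof}

\subsection{Analysis}

An entry need not be stored in full. We keep its cores, centers and radii, one representative vertex for each occupied position, and pointers to the entries it came from. By faithfulness, vertices occupying the same position in an entry for $A_i$ belong to the same members of $\F(A_i)$. They also have the same color. By (D2) and (D3), they have the same neighbors outside $A_i$ and belong to the same members of $\F(A)$.

In a candidate for $A$, the distance from a vertex of one child to a vertex of the other, or to a point of either core, depends only on positions. So smoothness and the distance conditions between $A_1$ and $A_2$ can be checked on representatives. For $X\in\F(A)$, the set $X\cap U$ is a union of sets $X'\cap U$ with $X'\in\F(A_1)\cup\F(A_2)$, and the representatives tell us which of these it contains. Lemma~\ref{lem:balls}(c) then gives its center and radius, and shows that the new core lies in the union of the old ones. The new positions, the color sets and faithfulness can now be read off from the representatives as well. Thus each candidate takes time polynomial in $\ell$ and $s$.

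An overlay is determined by saying where the path from the root to each leaf of the second core last meets the first core. So each band has at most $(5\ell s+1)^s$ overlays. If every node has at most $\sigma$ signatures, then all $2n-1$ tables are filled in time
\begin{equation}\label{eq:time}
\sigma^{O(1)}\,(\ell s+1)^{O(s)}\,n .
\end{equation}
Following the pointers from an entry for $V$ recovers its coloring. We arrive at the main theorem.

\begin{theorem}\label{thm:main}
Given $k$ and a graph $G$ with $n$ vertices and $m$ edges, one can find a $k$-leaf root of $G$, or determine that there is none, in time $k^{O(1)}m+2^{O(k^2\log k)}n$.
\end{theorem}

\begin{proof}
Reject if $G$ is not chordal. Otherwise apply Lemma~\ref{lem:decomp} and fill the tables. Lemma~\ref{lem:correct} gives correctness, Lemma~\ref{lem:count} and~\eqref{eq:time} give the running time, and Lemma~\ref{lem:fold}(b) constructs the tree.
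\end{proof}

The logarithm can be removed at the price of a larger polynomial.

\begin{theorem}\label{thm:square}
The same problem can be solved in time $2^{O(k^2)}n^{O(1)}$.
\end{theorem}

\begin{proof}
Test chordality, and then insert the vertices one at a time. Since placements restrict to induced subgraphs, it suffices to solve the problem for $G$ given a placement of $G-x$ of polynomial size.

Root this placement. At each node $p$, from the bottom up, merge one at a time the singletons placed at $p$ and the nonempty vertex sets of the subtrees below $p$. Finally merge $V\setminus\{x\}$ with $\{x\}$. For each set $A$ of the resulting binary tree, let $\F(A)$ consist of the nonempty sets $N[b]\cap A$ with $b\notin A$. Conditions (D1)--(D3) are immediate.

If $A$ was formed at $p$, then every tree path from $A$ to a vertex $b\notin A\cup\{x\}$ contains $p$. Hence $N[b]\cap A=B(p,\ell-\dist(b,p))\cap A$. So $\F(A)$ consists of a chain of at most $\ell+1$ sets and possibly the set $N[x]\cap A$. The families at $\{x\}$ and at $V$ have at most one member. The second bound of Lemma~\ref{lem:count} therefore applies at every node, and we conclude as in Theorem~\ref{thm:main}.
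\end{proof}

\section{Lower Bound}\label{sec:lower}

The reduction stores about $k$ bits in each of about $k$ branches of the tree. By Lemma~\ref{lem:heights}, a placement is easy to find once its depths are known, so we have to leave some freedom in the depths. We first show how to control this freedom.

\subsection{Restricting the Depths}

Let $\ell=2K$. Suppose that each vertex $v$ of a graph $H$ has a \emph{window} $W(v)$, a nonempty interval of integers in $[1,\ell-1]$. We require that any two windows are equal or disjoint, and that each window with more than one element lies entirely above $K$. A rooted placement of $H$ \emph{conforms} if $\depth(v)\in W(v)$ for all $v$.

\begin{lemma}\label{lem:frame}
In time polynomial in $\ell$ and $|V(H)|$, we can add $O(\ell)$ vertices to $H$ so that the resulting graph $G$ has a placement if and only if $H$ has a conforming placement.
\end{lemma}

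\begin{proof}
Let $F$ be the tree consisting of a path $p_{-K},\dots,p_K$, rooted at $p_0$, and two further paths, the \emph{rulers}. Each ruler has $6\ell+1$ nodes, and their middle nodes are $p_{-K}$ and $p_K$. Call a depth $j$ \emph{omitted} if $\ell-j$ and $\ell-j+1$ lie in a common window. Omitted depths are less than $K$, so no ruler node has one.

The new vertices are the nodes of $F$ whose depths are not omitted. Two of them are adjacent if they are within distance $\ell$ in $F$. A new vertex $f$ is adjacent to $v\in V(H)$ if $\depth_F(f)+g\le\ell$ for $g\in W(v)$. Because of the omissions, this does not depend on the choice of $g$. Given a conforming placement of $H$, we obtain a placement of $G$ by identifying its root with the root of $F$.

Conversely, take any placement of $G$, and let $f_{-3\ell},\dots,f_{3\ell}$ be the vertices of one ruler. Fix $i$ with $|i|\le2\ell$, and put $I_t=\{f_i,\dots,f_{i+t}\}$ for $0\le t\le\ell$. For $t<\ell$, the ball $N[f_{i+t-\ell}]$ contains $I_t$ but not $I_{t+1}$. By Lemma~\ref{lem:balls}(b), the diameters of these sets strictly increase. Since $I_\ell$ is a clique, its diameter is at most $\ell$, so $I_t$ has diameter exactly $t$. The cases $t=1,2$ show that $f_{-2\ell},\dots,f_{2\ell}$ occupy consecutive nodes of a path.

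Suppose that a vertex outside the ruler is adjacent to exactly those $f_i$ with $|i|\le j$, where $0\le j\le\ell$. If its nearest node on this path is $f_a$, at distance $\delta$, then its neighbors on the path are those with $|i-a|\le\ell-\delta$. Hence $a=0$ and $\delta=\ell-j$. Apply this to both rulers. We find that $p_{-K}$ and $p_K$ are joined by a path of length $2K$ that meets the two ruler paths only at its ends, and that each vertex $p_i$ of $G$ lies on it at the same place as in $F$. Root the placement at the midpoint of this path. For every $j\in[1,\ell]$ that is not omitted, there are now two new vertices in different branches of the root that have depth $j$, both here and in $F$.

Let $W(v)=[\alpha,\omega]$. Neither $\ell-\omega$ nor $\ell-\alpha+1$ is omitted. The vertex $v$ is adjacent to the two vertices of depth $\ell-\omega$. The path to one of them passes through the root, so $\depth(v)\le\omega$. It is not adjacent to those of depth $\ell-\alpha+1$, so $\depth(v)\ge\alpha$.
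\end{proof}

\subsection{Choosing Branches}

We use an intermediate assignment problem with a parameter $q\ge2$. There are $q$ \emph{bins} and a set of \emph{items}. Each item has a list of one to three allowed bins, and a set of \emph{tests} from $\{\pm1,\dots,\pm q\}$. An assignment of the items to allowed bins is \emph{valid} if no two distinct items in the same bin have opposite tests $+j$ and $-j$.

\begin{lemma}\label{lem:gadget}
In polynomial time we can construct a graph $H$ with windows, for $\ell=40q$, that has a conforming placement if and only if there is a valid assignment. The number of vertices is linear in $q$ plus the total number of items and tests.
\end{lemma}

\begin{proof}
Put $K=20q$, and call $e(v)=\depth(v)-K$ the \emph{offset} of $v$. By~\eqref{eq:lca}, a rooted placement must satisfy
\begin{equation}\label{eq:offset}
uv\text{ is an edge}\iff e(u)+e(v)\le2\lambda(u,v).
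\end{equation}

\emph{Construction.} Each bin has an \emph{anchor} vertex. For each item, write its list as $\beta_1\le\beta_2\le\beta_3$, repeating entries if necessary, and put $b_i=8q+4\beta_i$. The item has a \emph{gadget} with vertices $x_1,\dots,x_4$, $y_1,y_2,y_3$, $z_1,z_2,z_3$, and one vertex for each of its tests. The windows allow the following offsets, and they meet the requirements of Lemma~\ref{lem:frame}.
\[
\begin{array}{c|ccccc}
\text{vertex}&\text{anchor of }\beta&\text{test }{-j}&\text{test }{+j}&x_i&y_i,\ z_i\\\hline
\text{offsets}&-8q-4\beta&-4j&4j+1&[6q,6q+4]&[b_i,b_i+1]
\end{array}
\]
Two vertices that are not in a common gadget are adjacent exactly when their smallest allowed offsets have sum at most $0$. The edges inside a gadget are as follows.
\begin{itemize}
\item Each test vertex is adjacent to all other vertices of the gadget.
\item The sets $\{x_1,x_2,x_3,x_4\}$ and $\{y_1,y_2,y_3,x_4\}$ are cliques.
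\item For $i,j\le3$, the vertex $x_i$ is adjacent to $y_j$ when $\beta_j\le\beta_i$, and to $z_j$ when $j\ge i$ and $\beta_j=\beta_i$.
\end{itemize}

\emph{From a placement to an assignment.} Take a conforming placement. By~\eqref{eq:offset}, an edge whose offsets have positive sum has both ends in the same branch of the root. Such edges join the $x_i$ to each other, and join every other gadget vertex to some $x_i$. So each gadget lies in one branch.

In a given gadget, the four numbers $a_i=\lceil e(x_i)/2\rceil$ lie in $\{3q,3q+1,3q+2\}$. Hence $a_{i+1}\le a_i$ for some $i\le3$. Since $b_i$ is even, each edge of the path $z_i,x_i,y_i,x_{i+1}$ has $\lambda\ge a_{i+1}+b_i/2$. By~\eqref{eq:lca},
\[
2\lambda(z_i,x_{i+1})\ge2a_{i+1}+b_i\ge e(x_{i+1})+b_i .
\]
As $z_i$ and $x_{i+1}$ are nonadjacent, we must have $e(z_i)=b_i+1$. Now $z_i$ is adjacent to the anchor of $\beta_i$, and their offsets sum to $1$. So the gadget lies in the branch of that anchor. We assign the item to $\beta_i$.

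Items assigned to the same bin lie in the same branch. If two of them had opposite tests, those test vertices would have offset sum $1$ and $\lambda\ge1$. They are nonadjacent in $H$, so this would contradict~\eqref{eq:offset}. The assignment is therefore valid.

\emph{From an assignment to a placement.} Give the root one child for each bin. To \emph{hang} a vertex from a node means to place it at the end of a new path that descends from this node to the required depth. Hang each anchor from the node of its bin.

For each item, attach a new path, the \emph{trunk}, that descends from the node of its assigned bin to depth $12q$. Let $i^*$ be the first index for which $\beta_{i^*}$ is the assigned bin. Choose the offsets
\[
e(x_i)=\begin{cases}6q+2(i-1)&i\le i^*,\\ 6q+2(i-2)&i>i^*,\end{cases}
\qquad e(y_i)=b_i,\qquad e(z_i)=b_i+\delta_i,
\]
where $\delta_i$ is $1$ for $i=i^*$ and $0$ otherwise. For $i\le3$, the numbers $t_i=(e(x_i)+b_i)/2$ are nondecreasing integers between $1$ and $12q$. Give the trunk node of depth $t_i$ a new child, and hang $x_i$ and $z_i$ from this child. Hang the other vertices of the gadget from the bottom of the trunk.

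We check~\eqref{eq:offset} inside the gadget. The vertices at the bottom have offsets at most $12q$, so they form a clique, as required. The pair $x_i,z_i$ is adjacent because $\lambda(x_i,z_i)=t_i+1$. Every other pair consists of $x_i$ or $z_i$, for some $i\le3$, and a vertex $v$ that hangs from the bottom or belongs to a pair $x_j,z_j$ with $j>i$. For such a pair $\lambda=t_i$.
\begin{itemize}
\item The vertex $x_i$ is within distance $\ell$ of $v$ exactly when $e(v)\le b_i$. This holds for the tests and for each $x_j$. It holds for $y_j$ exactly when $\beta_j\le\beta_i$. It holds for $z_j$ exactly when $\beta_j=\beta_i$, since in that case $j\ne i^*$.
\item The vertex $z_i$ is within distance $\ell$ of $v$ exactly when $e(v)\le e(x_i)-\delta_i$. This holds for the tests and fails for each $y_j$ and $z_j$. It fails for $x_j$ because $e(x_j)>e(x_i)$ unless $i=i^*$ and $j=i+1$, in which case the offsets are equal and $\delta_i=1$.
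\end{itemize}
These are exactly the edges of the gadget.

For two vertices not in a common gadget, $\lambda$ is $1$ if they have the same bin and $0$ otherwise. By the table, the allowed offset sums of such a pair are either all at most $0$ or all at least $3$, with two exceptions. Apart from these exceptions, \eqref{eq:offset} holds whatever the bins. The first exception is $y_i$ or $z_i$ with the anchor of $\beta_i$, which is an edge. Its offset sum is $0$, except for $z_{i^*}$, where the sum is $1$ and $\lambda=1$. The second exception is a pair of opposite tests, which is a non-edge. Its offset sum is $1$, and $\lambda=0$ because the assignment is valid. So~\eqref{eq:offset} holds for all pairs.
\end{proof}

\subsection{Encoding a Formula}

\begin{theorem}\label{thm:lower}
Given a 3-SAT formula with $M$ clauses, one can construct in polynomial time an integer $k=O(\sqrt M)$ and a graph with $O(M)$ vertices that is a $k$-leaf power if and only if the formula is satisfiable. Consequently, under the Satisfiability Hypothesis, there is no $\varepsilon>0$ for which $k$-leaf powers can be recognized in time $2^{O(k^{2-\varepsilon})}n^{O(1)}$.
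\end{theorem}

\begin{proof}
Replace the occurrences of each variable by copies linked in a cycle of implications. This multiplies $M$ by a constant, and afterward each variable occurs in at most three clauses. Put $g=\lceil\sqrt M\rceil$, and split the clauses into at most $g$ groups of at most $g$ clauses each. A variable shares a group with fewer than $9g$ other variables. So we can greedily give each variable one of $9g$ \emph{rows} in such a way that distinct variables occurring in a common group have different rows.

Create $q=18g$ bins, one for each choice of a row and a sign. The bin of a literal is given by its sign and the row of its variable. There are two kinds of items.
\begin{itemize}
\item A variable is allowed in the bins of its two literals. It has the test $+j$ for each group $j$ in which it occurs.
\item A clause is allowed in the bins of its literals. It has the single test $-j$, where $j$ is its group.
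\end{itemize}
Suppose that a clause and a variable have opposite tests and a common allowed bin. Then the variable occurs in the group of the clause and has the same row as a variable of the clause, so it is that variable. An assignment is therefore valid exactly when no clause shares a bin with one of its own variables. Read the bin of each variable as naming its false literal. Validity then says that every clause has chosen a true literal. So there is a valid assignment if and only if the formula is satisfiable.

Lemmas~\ref{lem:gadget} and~\ref{lem:frame} produce the graph, with $k=40q+2$. A recognition algorithm with the stated running time would decide the formula in time $2^{O(M^{1-\varepsilon/2})}$, where we may assume $\varepsilon<2$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

For every fixed $k$, the $k$-leaf powers can be recognized in linear time with no sparsity assumption. Under the Satisfiability Hypothesis, the dependence on $k$ is optimal up to a factor $k^{o(1)}$ in the exponent.

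Two gaps remain. First, we have not obtained the parameter dependence of Theorem~\ref{thm:square} and the linear time of Theorem~\ref{thm:main} in a single algorithm. For a bound of $2^{O(k^2)}(n+m)$, it would suffice to find within that time a decomposition of width $O(k)$ whose families are unions of a bounded number of chains. Second, the graphs in Theorem~\ref{thm:lower} have degeneracy $d=\Theta(k^2)$. So the reduction is evidence against a singly exponential dependence on $k$ alone, but it does not exclude time $2^{O(k+d)}n^{O(1)}$, the possibility raised at the end of~\cite{EH}.

\begin{thebibliography}{99}
\small

\bibitem{AHU} A.~V. Aho, J.~E. Hopcroft, and J.~D. Ullman. \emph{The Design and Analysis of Computer Algorithms}. Addison-Wesley, 1974.

\bibitem{ASSU} A.~V. Aho, Y.~Sagiv, T.~G. Szymanski, and J.~D. Ullman. Inferring a tree from lowest common ancestors with an application to the optimization of relational expressions. \emph{SIAM J. Comput.} 10:405--421, 1981.

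\bibitem{BFMY} C.~Beeri, R.~Fagin, D.~Maier, and M.~Yannakakis. On the desirability of acyclic database schemes. \emph{J. ACM} 30:479--513, 1983.

\bibitem{BL} A.~Brandst\"adt and V.~B. Le. Structure and linear time recognition of 3-leaf powers. \emph{Inform. Process. Lett.} 98:133--138, 2006.

\bibitem{BLS} A.~Brandst\"adt, V.~B. Le, and R.~Sritharan. Structure and linear-time recognition of 4-leaf powers. \emph{ACM Trans. Algorithms} 5, Article 11, 2009.

\bibitem{CR} D.~Ceban and C.~Rosenke. Linear-time optimal leaf roots beyond 3-leaf powers. arXiv:2611.31464, 2026.

\bibitem{CK} M.-S. Chang and M.-T. Ko. The 3-Steiner root problem. In \emph{Proc. WG}, pages 109--120, 2007.

\bibitem{CJL} Z.-Z. Chen, T.~Jiang, and G.~Lin. Computing phylogenetic roots with bounded degrees and errors. \emph{SIAM J. Comput.} 32:864--879, 2003.

\bibitem{Cyg} M.~Cygan, F.~V. Fomin, A.~Golovnev, A.~S. Kulikov, I.~Mihajlin, J.~Pachocki, and A.~Soca{\l}a. Tight lower bounds on graph embedding problems. \emph{J. ACM} 64, 2017.

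\bibitem{Duc} G.~Ducoffe. The 4-Steiner root problem. In \emph{Proc. WG}, pages 14--26, 2019. Full version: arXiv:1810.02304.

\bibitem{DLN} M.~Dupr\'e la Tour, M.~Lafond, and N.~Ndiaye. Recognizing leaf powers and pairwise compatibility graphs is NP-complete. In \emph{Proc. SODA}, 2026. arXiv:2510.19763.

\bibitem{DLNV} M.~Dupr\'e la Tour, M.~Lafond, N.~Ndiaye, and A.~Vetta. $k$-Leaf powers cannot be characterized by a finite set of forbidden induced subgraphs for $k\ge5$. In \emph{Proc. ICALP}, pages 72:1--72:17, 2025.

\bibitem{EH} D.~Eppstein and E.~Havvaei. Parameterized leaf power recognition via embedding into graph products. \emph{Algorithmica} 82:2337--2359, 2020. arXiv:1810.02452.

\bibitem{FKW} M.~Farach, S.~Kannan, and T.~Warnow. A robust model for finding optimal evolutionary trees. \emph{Algorithmica} 13:155--179, 1995.

\bibitem{Kor} T.~Korhonen. A single-exponential time 2-approximation algorithm for treewidth. In \emph{Proc. FOCS}, 2021.

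\bibitem{Laf} M.~Lafond. Recognizing $k$-leaf powers in polynomial time, for constant $k$. \emph{ACM Trans. Algorithms} 19, Article 35, 2023. arXiv:2110.15421.

\bibitem{Leh} J.~Lehel. A characterization of totally balanced hypergraphs. \emph{Discrete Math.} 57:59--65, 1985.

\bibitem{MIT} MIT Hardness Group, J.~Brunner, E.~D. Demaine, F.~Frei, T.~Gomez, M.~Hecher, J.~Li, and J.~Lynch. ETH is dead, long live SH. arXiv:2611.02650, 2026.

\bibitem{NR} R.~Nevries and C.~Rosenke. Towards a characterization of leaf powers by clique arrangements. \emph{Graphs Combin.} 32:2053--2077, 2016.

\bibitem{NRT} N.~Nishimura, P.~Ragde, and D.~M. Thilikos. On graph powers for leaf-labeled trees. \emph{J. Algorithms} 42:69--108, 2002.

\bibitem{RSV} B.~Reed, K.~Smith, and A.~Vetta. Finding odd cycle transversals. \emph{Oper. Res. Lett.} 32:299--301, 2004.

\bibitem{SH} R.~E. Stearns and H.~B. Hunt III. Power indices and easier hard problems. \emph{Math. Systems Theory} 23:209--225, 1990.

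\bibitem{TY} R.~E. Tarjan and M.~Yannakakis. Simple linear-time algorithms to test chordality of graphs, test acyclicity of hypergraphs, and selectively reduce acyclic hypergraphs. \emph{SIAM J. Comput.} 13:566--579, 1984.

\bibitem{WB} P.~Wagner and A.~Brandst\"adt. The complete inclusion structure of leaf power classes. \emph{Theoret. Comput. Sci.} 410, 2009.

\end{thebibliography}
\end{document}
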